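\documentclass[a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\lm}{\lambda}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\ach}{\operatorname{arcosh}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The sharp Hausdorff--Young inequality for the nonlinear
Fourier transform on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Birkhoff map of the periodic defocusing NLS equation is a nonlinear
counterpart of Fourier series. We prove that this map and its inverse satisfy
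the Hausdorff--Young inequality with constant one, for all exponents
$1\le p\le 2$ and potentials of any size. For $1<p<2$ the plane waves are the
only extremisers. Both estimates follow from sharp bounds for the Lyapunov
exponent of a Dirac operator with an arbitrary stationary potential.
\end{abstract}

\section{Introduction}

The \emph{defocusing nonlinear Schr\"odinger equation} with periodic boundary
conditions,
\[
  \ii\partial_t u=-\partial_x^2u+2|u|^2u,\qquad x\in\T=\R/\Z,
\]
has canonical coordinates $(x_n,y_n)_{n\in\Z}$ on all of $L^2(\T)$ in which
each pair $(x_n,y_n)$ rotates at constant speed, see \cite{GK} and also
\cite{MV}. In particular, the \emph{actions} $I_n=(x_n^2+y_n^2)/2$ are
conserved. We write the \emph{Birkhoff map} in complex form,
\[
  \Omega\colon L^2(\T)\to\ell^2(\Z),\qquad
  \Omega(u)=\bigl((x_n-\ii y_n)/\sqrt2\,\bigr)_{n\in\Z}.
\]
It is a real analytic diffeomorphism. Up to normalisation its linear part at
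$u=0$ is the Fourier transform, and it satisfies Parseval's identity
$\n{\Omega(u)}_{\ell^2}=\n{u}_2$. Throughout, $\n{\cdot}_p$ is the $L^p$-norm
and $q=p/(p-1)$ is the exponent conjugate to $p$.

For Fourier series, interpolation leads from Parseval's identity to the
Hausdorff--Young inequality. This argument does not apply to nonlinear maps.
For the scattering transform, which plays the role of $\Omega$ on the line,
Muscalu, Tao \& Thiele \cite{MTT} asked whether the inequality nevertheless
holds with a constant independent of the exponent and the potential.
Suragan \cite{Su} recently showed that it does. We solve the corresponding
problem on the circle, and determine the best constant and the extremisers.

\begin{theorem}\label{t:birk}
For every $1\le p\le2$ and every $u\in L^2(\T)$,
\[
  \text{(i)}\quad \n{\Omega(u)}_{\ell^q}\le\n{u}_p,\qquad\qquad
  \text{(ii)}\quad \n{u}_q\le\n{\Omega(u)}_{\ell^p}.
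\]
\end{theorem}

Thus the linear inequalities hold unchanged, however large $u$ is. Since
$\n{\Omega(u)}_{\ell^p}$ is constant along the NLS flow, (ii) bounds the
$L^q$-norm of a solution for all time.

Theorem~\ref{t:birk} only involves the actions, and these make sense for any
$u\in L^1(\T)$. Let $\Delta(\lm)$ be the trace of the monodromy matrix of the
Zakharov--Shabat operator
\[
  L(u)=\begin{pmatrix}\ii&0\\0&-\ii\end{pmatrix}\frac{\mathrm d}{\mathrm dx}
      +\begin{pmatrix}0&u\\\bar u&0\end{pmatrix}.
\]
The components of $\{\lm\in\R:|\Delta(\lm)|>2\}$ are the \emph{open gaps}
$(\lm_n^-,\lm_n^+)$. The action of a collapsed gap is zero, and otherwise
\begin{equation}\label{action}
  I_n=\frac2\pi\int_{\lm_n^-}^{\lm_n^+}\ach\frac{|\Delta(\lm)|}{2}\dd\lm .
\end{equation}
For $u\in L^2$ this formula is derived in \cite[Section~2]{Mo}. For
$u\in L^1$ we take it as the definition.

\begin{theorem}\label{t:act}
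For every $1\le p\le2$ and every $u\in L^1(\T)$,
\[
  \text{(i)}\quad \n{(I_n^{1/2})}_{\ell^q}\le\n{u}_p,\qquad\qquad
  \text{(ii)}\quad \n{u}_q\le\n{(I_n^{1/2})}_{\ell^p}.
\]
If $1<p<2$, then the two sides of either inequality are finite and equal if
and only if $u=A\e^{-2\pi\ii nx}$ with $A\in\C$ and $n\in\Z$.
\end{theorem}

We record two consequences. Both become equalities for plane waves.

\begin{corollary}\label{c:gap}
The gap lengths $\gamma_n=\lm_n^+-\lm_n^-$ satisfy
$\n{(\gamma_n)}_{\ell^q}\le2\n{u}_p$ for $1\le p\le2$. Moreover, if
$\n{u}_2=1$, then
\[
  \int_\T|u|^2\log|u|^2\dd x\le\sum_{n\in\Z}I_n\log\frac1{I_n}.
\]
\end{corollary}

The integrand in \eqref{action} is the Lyapunov exponent of $L(u)$, and the
estimate behind Theorem~\ref{t:act} does not need periodicity. Let $(X,\mu)$
be a $\sigma$-finite measure space with a jointly measurable, measure
preserving flow $(T_x)_{x\in\R}$ which acts strongly continuously on $L^1(X)$.
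We call $u\in L^1(X)$ a \emph{stationary potential}. It stands for the family
of functions $x\mapsto u(T_x\omega)$, $\omega\in X$, and $\n{u}_p$ then
denotes the norm of $L^p(X)$. In Section~\ref{s:setup} we attach to $u$ a
bounded function $v\ge0$ on $\R$. Up to null sets, it has the following meaning
in the three main examples.
\begin{itemize}
\item[(P)] If $X=\R/\ell\Z$ with Lebesgue measure, then
$v=\ach_+(|\Delta|/2)$. Here $\Delta$ refers to the period $\ell$, and
$\ach_+t=\ach\max(t,1)$.
\item[(E)] If $\mu$ is an ergodic probability measure, then $v$ is the
Lyapunov exponent.
\item[(S)] If $X=\R$ with Lebesgue measure, then $v=\log|a|$, where $1/a$ is
the transmission coefficient.
\end{itemize}
We call $v$ the Lyapunov exponent in all cases. For $r\ge1$ put
\[
  s_r=\int_0^\pi\sin^r\alpha\dd\alpha=\int_{-1}^1(1-\lm^2)^{(r-1)/2}\dd\lm .
\]

\begin{theorem}\label{t:lyap}
Every stationary potential satisfies
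\begin{align*}
  &\text{(i)}\quad \int_\R v^{q-1}\dd\lm\le s_q\n{u}_p^q, && 1<p\le2,\\
  &\text{(ii)}\quad \int_{\{v>0\}} v^{p-1}\dd\lm\ge s_p\n{u}_q^p, && 1\le p\le2.
\end{align*}
Constant potentials on $\T$ give equality in both estimates.
\end{theorem}

In other words, $\n{v}_{L^r(\R)}\le s_{r+1}^{1/r}\int_X|u|^{1+1/r}\dd\mu$ for
$r\ge1$, and the opposite inequality holds for $0<r\le1$. Letting the period
tend to infinity, we also obtain a stronger form of the inequality known on the
line. For $A\ge1$ let
\[
  \Psi_q(A)=\frac1\pi\int_{-\pi/2}^{\pi/2}
  \bigl(\ach_+(A\cos\theta)\bigr)^{q-1}\dd\theta .
\]

\begin{corollary}\label{c:line}
For $1<p\le2$ and $u\in L^1(\R)\cap L^p(\R)$,
\[
  \int_\R\Psi_q(|a(\lm)|)\dd\lm\le s_q\n{u}_p^q,
\]
and the constant $s_q$ is optimal. Furthermore,
\begin{equation}\label{psi}
  \Psi_q(A)\ge
  \max\Bigl\{\frac{s_q}{\pi}(\log A^2)^{q/2},\ (\log A)^{q-1}\Bigr\}.
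\end{equation}
\end{corollary}

\emph{Outline.} We fix the potential and construct a linear operator $U$ which
takes functions $w$ of the spectral parameter to functions of $\omega\in X$
and an auxiliary angle $\alpha$. It is built from all powers of the Weyl
function, and satisfies
\[
  \n{Uw}_{L^2_\omega L^2_\alpha}^2=\int|w|^2v\dd\lm,\qquad
  \n{Uw}_{L^\infty_\omega L^1_\alpha}\le\int|w|\dd\lm,\qquad
  U1=\Im(u\e^{-\ii\alpha}).
\]
Interpolation in mixed norms then gives Theorem~\ref{t:lyap}. The angle is what
makes the result sharp: for $u=1$ the operator $U$ is the change of variables
$\lm=\cos\alpha$, so nothing is lost at any exponent. To pass to the actions,
we show that $v^2+\lm^2$ is concave on each gap. This allows us to compare the
graph of $v$ with the semicircle enclosing the same area, whose radius is
$I_n^{1/2}$.

\emph{Related results.} On the line, the work of Christ \& Kiselev \cite{CK}
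gives
\begin{equation}\label{line}
  \Bigl(\frac1\pi\int_\R(\log|a|^2)^{q/2}\dd\lm\Bigr)^{1/q}\le C_p\n{u}_p,
  \qquad 1<p<2,
\end{equation}
with constants that blow up as $p\to2$. Kova\v c \cite{Kv} proved uniformity in
a Cantor group model, and Suragan \cite{Su} proved \eqref{line} with $C_p=1$,
together with an analogue for sequences on $\Z$. Two ideas used here come from
\cite{Su}: to treat the powers of a reflection coefficient as coordinates in a
Hilbert space, and to interpolate a linear operator obtained by freezing the
potential. By \eqref{psi}, Corollary~\ref{c:line} contains \eqref{line} with
$C_p=1$, and it controls a higher power of $\log|a|$ where $|a|$ is large.
Kova\v c, Oliveira e Silva \& Rup\v ci\'c \cite{KOR} suggested that the best
constant in \eqref{line} itself is the Babenko--Beckner constant. We do not
address that question.

On the circle, Korotyaev \cite{Ko} proved global $L^2$-based estimates between
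the potential, the gaps and the actions. The case $p=2$ of the gap estimate in
Corollary~\ref{c:gap} belongs to that theory. For $1<p<2$ the estimates we know
of are locally uniform or have constants depending on the size of the
potential, see \cite{KM} for Birkhoff coordinates in Fourier--Lebesgue spaces
and \cite{LM} for eigenvalues of Dirac operators with $L^p$-potentials. To our
knowledge, Theorem~\ref{t:birk} was not known even with an unspecified absolute
constant.

The case $p=2$ of Theorem~\ref{t:lyap} is the classical trace formula, and
bounds of the type (ii) with $p=1$ follow from trace formulas for the
potential, see \cite{CG}. The function $g$ of Section~\ref{s:setup} is a form
of the Floquet exponent of Johnson \& Moser \cite{JM}, and
Lemma~\ref{l:kotani} is a polarised version of an identity of Kotani \cite{Kt}.
The shape of $v$ on a gap was studied by Kargaev \& Korotyaev \cite{KK}, and
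the bound $\gamma_n^2\le4I_n$, which we recover, is known from this line of
work. Contour integration of a power of the quasimomentum, which gives
Lemma~\ref{l:gap}, is a device used for Sobolev estimates in \cite{Ko,Mo}.

\emph{Organisation of the paper.} Section~\ref{s:setup} introduces the Weyl
function and the Lyapunov exponent, and Section~\ref{s:iso} constructs the
operator $U$. Theorem~\ref{t:lyap} is proved in Section~\ref{s:lyap}, the
results on the circle in Section~\ref{s:act}, and Corollary~\ref{c:line} in
Section~\ref{s:line}. The appendix verifies (P), (E) and (S).

\section{Setup}\label{s:setup}

Fix a stationary potential $u$. After removing an invariant null set from $X$,
the function $x\mapsto u(T_x\omega)$ is locally integrable for every $\omega$.
A prime denotes differentiation along the flow. If $f=(f_1,f_2)$ solves
$Lf=zf$, then $m=f_1/f_2$ solves the Riccati equation
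\begin{equation}\label{ric}
  m'=-2\ii zm+\ii(u+\bar um^2).
\end{equation}
Conversely, a solution of \eqref{ric} gives the solution
\begin{equation}\label{sol}
  f(x)=\binom{m(x)}{1}\exp\int_0^x(\ii z-\ii\bar um)\dd t
\end{equation}
of $Lf=zf$. Since
\[
  (|m|^2)'=4\Im z\,|m|^2+2\Re(\ii u\bar m)(1-|m|^2),
\]
the unit disc is invariant for decreasing $x$ if $\Im z>0$, and for increasing
$x$ if $\Im z<0$. For $\pm\Im z>0$ take the solution of \eqref{ric} which
vanishes at $x=\pm N$. Dirac operators with locally integrable potential are in
the limit point case at both ends \cite{CG}, so this solution converges as
$N\to\infty$, locally uniformly in $z$. The value of the limit at $x=0$ is the
\emph{Weyl function} $m(\omega,z)$. It is measurable in $\omega$, holomorphic
in $z\in\C\setminus\R$ and bounded by one, and $x\mapsto m(T_x\omega,z)$ solves
\eqref{ric}. We write $m(z)$ for $m(\cdot,z)$.

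\begin{lemma}\label{l:asy}
One has $\n{m(z)}_1\le\n{u}_1/|\Im z|$. As $y\to+\infty$,
\[
  2\ii y\,m(\ii y)\to u,\qquad y\,m(\ii y)^j\to0\quad(j\ge2),
  \qquad\text{in }L^1(X).
\]
\end{lemma}

\begin{proof}
Let $\Im z>0$. As $m$ is bounded, integration of \eqref{ric} gives
\[
  m(z)=-\ii\int_0^\infty\e^{2\ii zt}\,(u+\bar um(z)^2)\circ T_t\dd t .
\]
This implies the first claim, and the case $\Im z<0$ is analogous. The bound
$\n{um}_1\le K\n{m}_1+\int_{|u|>K}|u|\dd\mu$, valid for all $K>0$, then shows
that $\n{um(\ii y)}_1\to0$. Since $2y\e^{-2yt}$ is an approximate identity on
$t>0$, the integral formula yields $2\ii y\,m(\ii y)\to u$. Finally,
$|2ym^j|\le|2\ii ym-u|+|um|$ for $j\ge2$.
\end{proof}

For $z\in\C\setminus\R$ define
\[
  g(z)=-\int_X\bar u\,m(z)\dd\mu,\qquad M(z)=\bigl(m(z)^j\bigr)_{j\ge1}.
\]
The function $g$ is holomorphic and $|g|\le\n{u}_1$. Inner products are linear
in the first argument.

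\begin{lemma}\label{l:kotani}
The map $M$ takes values in $L^2(X;\ell^2)$ and is locally bounded there. For
all $z,\zeta\in\C\setminus\R$,
\begin{equation}\label{kotani}
  2(z-\bar\zeta)\,\langle M(z),M(\zeta)\rangle=g(z)-\overline{g(\zeta)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $m=m(z)$, $\tilde m=\overline{m(\zeta)}$ and $h=m\tilde m$. By \eqref{ric},
\[
  h'=-2\ii(z-\bar\zeta)h+\ii(u\tilde m-\bar um)(1-h).
\]
Let $0<\rho<1$. By Lemma~\ref{l:asy}, both $\log(1-\rho h)$ and its derivative
along the flow are integrable. As $\mu$ is invariant, the derivative has
integral zero. Hence
\begin{equation}\label{rho}
  2(z-\bar\zeta)\int_X\frac{h}{1-\rho h}\dd\mu
  =\int_X(u\tilde m-\bar um)\,\frac{1-h}{1-\rho h}\dd\mu .
\end{equation}
Since $|1-h|\le2|1-\rho h|$, the integrand on the right is bounded by $4|u|$.
For $\zeta=z$ we have $h=|m|^2$, and monotone convergence gives
\[
  \n{M(z)}^2=\int_X\frac{|m|^2}{1-|m|^2}\dd\mu\le\frac{\n{u}_1}{|\Im z|}.
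\]
In particular $|m|<1$ almost everywhere. For general $\zeta$, the integrand on
the left of \eqref{rho} is bounded by the integrable function
$\sum_{j\ge1}|m|^j|\tilde m|^j$. So we may let $\rho\to1$ on both sides, which
gives \eqref{kotani}.
\end{proof}

Taking $\zeta=\bar z$ and $\zeta=z$ in \eqref{kotani}, we find
\[
  g(\bar z)=\overline{g(z)},\qquad \Im g(z)=2\Im z\,\n{M(z)}^2 .
\]
Thus $g$ is a bounded Herglotz function. We define the \emph{Lyapunov exponent}
for almost every real $\lm$ by
\[
  v(\lm)=\Im g(\lm+\ii0),\qquad 0\le v\le\n{u}_1 .
\]
Because $g$ is bounded, its Herglotz representation has no linear term and its
measure is $v\dd\lm/\pi$. With $r_z(\lm)=1/(\lm-z)$, identity \eqref{kotani}
therefore reads
\begin{equation}\label{gram}
  \langle M(z),M(\zeta)\rangle
  =\frac1{2\pi}\int_\R r_z\,\overline{r_\zeta}\,v\dd\lm,
  \qquad z,\zeta\in\C\setminus\R.
\end{equation}
The case $z=\bar\zeta$ follows by passing to the limit. Indeed, $M$ is locally
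bounded and pointwise continuous in $z$, hence weakly continuous.

The following lemma is proved in Appendix~\ref{a:ex}.

\begin{lemma}\label{l:ex}
In the examples (P), (E) and (S), the function $v$ has the meaning stated in
the introduction. In case (P), moreover,
$\Delta(z)=2\cos(\ell z+g(z))$ for $z\in\C\setminus\R$.
\end{lemma}

\section{Constructing the Isometry}\label{s:iso}

Let $\Sigma=\{v>0\}$ and $\mathcal H=L^2(\Sigma,v\dd\lm)$. Functions on
$\Sigma$ are extended to $\R$ by zero. By the theorems of Fatou and Fubini, the
limits
\[
  m_\pm(\omega,\lm)=m(\omega,\lm\pm\ii0)
\]
exist for almost every $(\omega,\lm)$, and $|m_\pm|\le1$.

\begin{lemma}\label{l:W}
There is a linear map $W=(W_j)_{j\ge1}\colon\mathcal H\to L^2(X;\ell^2)$ with
$Wr_z=M(z)$ and $2\pi\n{Ww}^2=\n{w}_{\mathcal H}^2$. If
$w\in\mathcal H\cap L^1(\Sigma)$, then
\begin{equation}\label{Wj}
  W_jw=\frac1{2\pi\ii}\int_\Sigma w\,(m_+^j-m_-^j)\dd\lm
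  \qquad\text{a.e. on }X.
\end{equation}
\end{lemma}

\begin{proof}
For $\varphi\in\mathcal H$ the function $\bar\varphi v$ lies in $L^2(\R)$. By
the Sokhotski--Plemelj formula, its Cauchy integral
$z\mapsto\langle r_z,\varphi\rangle_{\mathcal H}$ has the jump
$2\pi\ii\bar\varphi v$ across the real axis. Hence the functions $r_z$ span a
dense subspace of $\mathcal H$, and \eqref{gram} gives the existence of $W$.

Let $f\in L^1(X)\cap L^2(X)$ and $\varphi=W_j^*f$. Then
\[
  \int_X m(z)^j\bar f\dd\mu=\langle W_jr_z,f\rangle
  =\langle r_z,\varphi\rangle_{\mathcal H}.
\]
We compare the jumps of both sides, using dominated convergence on the left,
and obtain
\[
  \int_X(m_+^j-m_-^j)\bar f\dd\mu=2\pi\ii\,\bar\varphi v
  \qquad\text{a.e. on }\R .
\]
Now multiply by $w$ and integrate. The right hand side becomes
$2\pi\ii\langle W_jw,f\rangle$, and Fubini's theorem applies on the left. Since
$f$ is arbitrary, \eqref{Wj} follows.
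\end{proof}

We regard the $W_jw$ as Fourier coefficients on an auxiliary circle
$\mathbb S=\R/2\pi\Z$, which carries the measure $\mathrm d\alpha/2$. For
$w\in\mathcal H$ set
\[
  Uw(\omega,\alpha)=\ii\sum_{j\ge1}\Bigl(W_jw(\omega)\,\e^{-\ii j\alpha}
  -\overline{W_j\bar w(\omega)}\,\e^{\ii j\alpha}\Bigr).
\]
The series converges in $L^2(X\times\mathbb S)$, and $U$ is complex linear. For
a function $\Phi$ on $X\times\mathbb S$ we use the mixed norms
\[
  \n{\Phi}_{t,r}
  =\bigl\lVert\,\n{\Phi(\omega,\cdot)}_{L^r(\mathbb S)}\bigr\rVert_{L^t(X)} .
\]
The potential enters through the function
\begin{equation}\label{S}
  S(\omega,\alpha)=\Im\bigl(u(\omega)\e^{-\ii\alpha}\bigr),\qquad
  \n{S}_{t,r}=s_r^{1/r}\n{u}_t\quad(1\le r<\infty).
\end{equation}

\begin{proposition}\label{p:U}
The operator $U$ has the following properties.
\begin{itemize}
\item[(i)] $\n{Uw}_{2,2}^2=\int_\Sigma|w|^2v\dd\lm$ for $w\in\mathcal H$.
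\item[(ii)] $\n{Uw}_{\infty,1}\le\int_\Sigma|w|\dd\lm$ for
$w\in\mathcal H\cap L^1(\Sigma)$.
\item[(iii)] $\int_{X\times\mathbb S}S\,Uw=\int_\Sigma wv\dd\lm$ for real
$w\in\mathcal H\cap L^1(\Sigma)$.
\item[(iv)] If $v\in L^1(\R)$, then $U1=S$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Parseval's identity on $\mathbb S$ and Lemma~\ref{l:W},
\[
  \n{Uw}_{2,2}^2=\pi\bigl(\n{Ww}^2+\n{W\bar w}^2\bigr)=\n{w}_{\mathcal H}^2 .
\]

(ii) For $|b|<1$ the Poisson kernel
$P(b,\alpha)=1+2\Re\sum_{j\ge1}b^j\e^{-\ii j\alpha}$ is positive, and its
integral over $\mathbb S$ is $\pi$. For $0<\rho<1$ let $U_\rho w$ be the Abel
mean of $Uw$, in which the $j$th term is multiplied by $\rho^j$. By \eqref{Wj},
\[
  U_\rho w=\frac1{2\pi}\int_\Sigma
  w\,\bigl(P(\rho m_+,\alpha)-P(\rho m_-,\alpha)\bigr)\dd\lm .
\]
Hence, for almost every $\omega$ and all $\rho$, the $L^1(\mathbb S)$-norm of
$U_\rho w(\omega,\cdot)$ is at most $\int|w|\dd\lm$. As $\rho\to1$ these
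functions converge to $Uw(\omega,\cdot)$ in $L^2(\mathbb S)$, which proves the
claim.

(iii) The integral converges absolutely by (ii). Only the term $j=1$ of $Uw$
contributes, and for real $w$ this term is $-2\Im(W_1w\,\e^{-\ii\alpha})$.
Therefore
\[
  \int_{X\times\mathbb S}S\,Uw=-\pi\Re\int_X\bar u\,W_1w\dd\mu .
\]
It remains to insert \eqref{Wj} and to use
\[
  \int_X\bar u\,(m_+-m_-)\dd\mu=g(\lm-\ii0)-g(\lm+\ii0)=-2\ii v(\lm).
\]

(iv) If $v$ is integrable, then $-\ii y\,r_{\ii y}\to1$ in $\mathcal H$ as
$y\to+\infty$, by dominated convergence. So $-\ii y\,m(\ii y)^j\to W_j1$ in
$L^2(X)$. By Lemma~\ref{l:asy}, $W_11=-u/2$ and $W_j1=0$ for $j\ge2$. This
means $U1=S$.
\end{proof}

\section{Estimating the Lyapunov Exponent}\label{s:lyap}

We need the following case of the Riesz--Thorin theorem for mixed norms, due
to Benedek \& Panzone \cite{BP}. Let $V$ be a linear operator from the
integrable simple functions on a $\sigma$-finite measure space to the
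measurable functions on $X\times\mathbb S$. If
$\n{Vf}_{\infty,1}\le\n{f}_1$ and $\n{Vf}_{2,2}\le\n{f}_2$ for all such $f$,
then $\n{Vf}_{q,p}\le\n{f}_p$ for $1<p<2$.

\begin{lemma}\label{l:int}
For $1\le p\le2$ and $w\in\mathcal H$,
\[
  \n{Uw}_{q,p}\le\Bigl(\int_\Sigma|w|^pv^{p-1}\dd\lm\Bigr)^{1/p}.
\]
\end{lemma}

\begin{proof}
Equip $\Sigma$ with the $\sigma$-finite measure $\mathrm d\nu=\mathrm d\lm/v$.
The right hand side is the $L^p(\nu)$-norm of $f=wv$, and we may assume that it
is finite. The cases $p=2$ and $p=1$ are parts (i) and (ii) of
Proposition~\ref{p:U}. They show that $Vf=U(f/v)$ satisfies the hypotheses
above, so the claim holds when $f$ is simple. In general, approximate $f$ by
simple functions in both $L^p(\nu)$ and $L^2(\nu)$. Their images converge to
$Uw$ in $L^2(X\times\mathbb S)$, hence almost everywhere along a subsequence,
and Fatou's lemma applies.
\end{proof}

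\begin{proof}[Proof of Theorem~\ref{t:lyap}]
(i) Let $E$ be a bounded measurable subset of $\Sigma$, and let $w$ equal
$v^{q-2}$ on $E$ and zero elsewhere. This function is bounded, so it lies in
$\mathcal H\cap L^1(\Sigma)$. Since $pq=p+q$, we have
$w^pv^{p-1}=wv=v^{q-1}$ on $E$. Proposition~\ref{p:U}\,(iii), H\"older's
inequality in both variables, \eqref{S} and Lemma~\ref{l:int} give
\[
  \int_Ev^{q-1}\dd\lm\le\n{S}_{p,q}\n{Uw}_{q,p}
  \le s_q^{1/q}\n{u}_p\Bigl(\int_Ev^{q-1}\dd\lm\Bigr)^{1/p}.
\]
The integral is finite, hence it is at most $s_q\n{u}_p^q$. Now let $E$
increase to $\Sigma$.

(ii) We may assume that $\int_\Sigma v^{p-1}\dd\lm$ is finite. As $v$ is
bounded, it is then integrable, and $U1=S$ by Proposition~\ref{p:U}\,(iv).
Consequently,
\[
  s_p^{1/p}\n{u}_q=\n{U1}_{q,p}\le\Bigl(\int_\Sigma v^{p-1}\dd\lm\Bigr)^{1/p}.
\]

Finally, for a constant $u=A$ on $\T$ one has
$\Delta(\lm)=2\cos\sqrt{\lm^2-|A|^2}$. Thus $v=(|A|^2-\lm^2)_+^{1/2}$, and both
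estimates are equalities.
\end{proof}

\section{Estimating the Actions}\label{s:act}

In this section $X=\T$ and $v=\ach_+(|\Delta|/2)$. The \emph{quasimomentum}
$\kappa(z)=z+g(z)$ satisfies $2\cos\kappa=\Delta$ by Lemma~\ref{l:ex}. We first
recall its behaviour on the real axis.

The cluster set of $\kappa$ at a real point $\lm$, taken from the upper half
plane, is compact and connected. It consists of solutions of
$2\cos\kappa=\Delta(\lm)$, so it is a single point. Hence $\kappa$ extends
continuously to the closed upper half plane. We write $\kappa(\lm)$ for these
boundary values, so that $\Im\kappa=v$ on $\R$. On an open gap, $\Re\kappa$
lies in $\pi\Z$ and is therefore constant. Since $g$ is bounded, so is the gap.
On an interval where $|\Delta|<2$, the Herglotz function $g$ is real, hence
nondecreasing. The remaining points, where $|\Delta|=2$, form a discrete set.
It follows that $\Re\kappa$ is nondecreasing on $\R$.

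\begin{lemma}\label{l:gap}
Let $G=(c-d,c+d)$ be an open gap. Then either $v^2+\lm^2$ is strictly concave
on $G$, or $G$ is the only open gap and $v=(d^2-(\lm-c)^2)^{1/2}$ on $G$.
\end{lemma}

\begin{proof}
Let $\kappa_G$ be the value of $\Re\kappa$ on $G$, and consider
\[
  F(z)=(\kappa(z)-\kappa_G)^2-z^2 .
\]
This function satisfies $F(\bar z)=\overline{F(z)}$ and $F(z)=O(1+|z|)$. On $G$
it has the real boundary values $-v^2-\lm^2$, so it is holomorphic on
$(\C\setminus\R)\cup G$. We apply Cauchy's formula for $F''(\lm)$, $\lm\in G$,
in a large disc slit along $\R\setminus G$. The contribution of the circle
tends to zero as the radius grows, and $\Im F=2(\Re\kappa-\kappa_G)v$ on the
upper side of the slits. Therefore
\[
  -(v^2+\lm^2)''=\frac4\pi\int_{\R\setminus G}
  \frac{(\Re\kappa(t)-\kappa_G)\,v(t)}{(t-\lm)^3}\dd t,\qquad\lm\in G.
\]
The integrand is continuous, and it is nonnegative because $\Re\kappa$ is
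nondecreasing. So the first alternative holds unless $\Im F$ vanishes on all of
$\R$. In that case $F$ is entire, and by its growth it is affine. Then
$(\kappa-\kappa_G)^2$ is a monic quadratic polynomial which vanishes at
$c\pm d$. It thus equals $(z-c)^2-d^2$, and the second alternative follows.
\end{proof}

The comparison with a semicircle uses the classical argument that two
distribution functions cross only once, see \cite{KN}.

\begin{lemma}\label{l:comp}
Let $f$ be continuous on a nondegenerate compact interval $J$, positive in the
interior and zero at the endpoints. Suppose that $f(\lm)^2+\lm^2$ is concave,
and define $R>0$ by $\int_Jf\dd\lm=\pi R^2/2$. Then $|J|\le2R$ and
\[
  \int_Jf^{r-1}\dd\lm\le s_rR^r\quad(1<r\le2),\qquad
  \int_Jf^{r-1}\dd\lm\ge s_rR^r\quad(r\ge2).
\]
If the concavity is strict and $r\ne2$, then these two inequalities are strict.
\end{lemma}

\begin{proof}
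As $f^2$ is concave, the set $\{f>y\}$ is an interval for each $y\ge0$. Let
$d(y)$ be half its length. If $y<\max f$ and $c$ is the midpoint of this
interval, then the concave function $f^2+(\lm-c)^2$ takes the value
$y^2+d(y)^2$ at both endpoints. Hence
\begin{equation}\label{semi}
  f(\lm)^2\ge y^2+d(y)^2-(\lm-c)^2,\qquad|\lm-c|\le d(y).
\end{equation}
For $y=0$, taking square roots and integrating gives $d(0)\le R$, which is the
first claim. For $y_1>y$, estimate \eqref{semi} shows that
$d(y_1)^2\ge y^2+d(y)^2-y_1^2$. Since $d(y)=0$ for $y\ge\max f$, the function
$y^2+d(y)^2$ is nondecreasing on all of $[0,\infty)$.

For the semicircle of radius $R$ the corresponding half length is
$d_0(y)=(R^2-y^2)_+^{1/2}$. Let $y_0$ be the infimum of all $y\ge0$ with
$y^2+d(y)^2\ge R^2$. Then $d<d_0$ on $(0,y_0)$ and $d\ge d_0$ on
$(y_0,\infty)$. By the layer cake formula,
\[
  \int_Jf^{r-1}\dd\lm-s_rR^r=2(r-1)\int_0^\infty y^{r-2}(d-d_0)\dd y,
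\]
and this vanishes for $r=2$ by the choice of $R$. If $y_0>0$, we may therefore
replace $y^{r-2}$ by $y^{r-2}-y_0^{r-2}$. For $r\ne2$ the new integrand has the
sign of $r-2$ wherever it is nonzero, and it is nonzero on $(0,y_0)$. This
gives the strict inequalities.

If $y_0=0$, then $d\ge d_0$ forces $d=d_0$ almost everywhere. Equality then
holds for all $r$, and $d(0)=R=\max f$. This cannot happen under strict
concavity, because then \eqref{semi} with $y=0$ is strict at $\lm=c$, so that
$f(c)>d(0)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:birk} and \ref{t:act}]
Since $|\Omega(u)_n|^2=I_n$, it suffices to prove Theorem~\ref{t:act}. By
Lemma~\ref{l:gap} we may apply Lemma~\ref{l:comp} to $v$ on each open gap, and
\eqref{action} shows that $R=I_n^{1/2}$. We sum over the gaps and use
Theorem~\ref{t:lyap}. For $1<p\le2$ this gives
\begin{align}
  s_q\sum_nI_n^{q/2}&\le\int_\Sigma v^{q-1}\dd\lm\le s_q\n{u}_p^q,\label{c1}\\
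  s_p\n{u}_q^p&\le\int_\Sigma v^{p-1}\dd\lm\le s_p\sum_nI_n^{p/2}.\label{c2}
\end{align}
The second line also holds for $p=1$, because $s_1=2$ and
$\gamma_n\le2I_n^{1/2}$. Letting $r\to\infty$ in Lemma~\ref{l:comp} gives
$I_n^{1/2}\le\sup v\le\n{u}_1$, which is (i) for $p=1$.

We turn to the cases of equality. If $u=A\e^{-2\pi\ii nx}$, then conjugation
with $\operatorname{diag}(\e^{-\ii\pi nx},\e^{\ii\pi nx})$ turns $L(u)$ into
$L(A)+n\pi$. So $I_n=|A|^2$, all other actions vanish, and equality holds.

Conversely, let $1<p<2$ and $u\ne0$, and suppose that (i) or (ii) is an
equality between finite numbers. By (ii) there is an open gap. By \eqref{c1} or
\eqref{c2}, equality holds in Lemma~\ref{l:comp} for this gap, with $r=q$ or
$r=p$. So we are in the second case of Lemma~\ref{l:gap}. The only nonzero
action is then $d^2$, and $d$ equals $\n{u}_p$ or $\n{u}_q$, respectively. On
the other hand, $d=v(c)\le\n{u}_1$. The case of equality in H\"older's
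inequality shows that $|u|=d$ almost everywhere.

By \eqref{ric}, the functions $m(c+\ii\varepsilon)$, $0<\varepsilon<1$, are
equicontinuous on $\T$. Along a sequence $\varepsilon\to0$ they converge
uniformly to a solution $m_*$ of \eqref{ric} with $z=c$. It satisfies
\[
  |m_*|\le1,\qquad-\Im\int_\T\bar um_*\dd x=v(c)=d .
\]
This forces $m_*=-\ii u/d$ almost everywhere. Then $u+\bar um_*^2=0$, and
\eqref{ric} reduces to $m_*'=-2\ii cm_*$. As $m_*$ is periodic,
$u=\ii d\,m_*$ is a plane wave of the stated form.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gap}]
The first claim follows from $\gamma_n\le2I_n^{1/2}$ and
Theorem~\ref{t:act}\,(i). For the second we differentiate at $p=2$, as in
Hirschman's proof of the linear case. Let $\n{u}_2=1$, so that $\sum I_n=1$,
and put $\varepsilon=(2-p)/p=(q-2)/q$. The difference quotients of
$t\mapsto b^t$ are monotone for each $b\ge0$. Hence, as $p\uparrow2$,
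\[
  \frac{\log\n{u}_p}{\varepsilon}\to-\frac12\int_\T|u|^2\log|u|^2\dd x,\qquad
  \frac{\log\n{(I_n^{1/2})}_{\ell^q}}{\varepsilon}\to\frac12\sum_nI_n\log I_n
\]
by monotone convergence, where the value $-\infty$ is allowed. Now apply
Theorem~\ref{t:act}\,(i).
\end{proof}

\section{Potentials on the Line}\label{s:line}

For $u\in L^1(\R)$ and $\Im z\ge0$, the Jost solution $f$ of $Lf=zf$ is
determined by $\e^{-\ii zx}f(x)\to(0,1)$ as $x\to+\infty$, and
\[
  a(z)=\lim_{x\to-\infty}\e^{-\ii zx}f_2(x).
\]
The Volterra equation for $f$ shows that $a$ is continuous in $z$ on the closed
upper half plane, and that $a(z)$ depends continuously on $u\in L^1(\R)$.

\begin{proof}[Proof of Corollary~\ref{c:line}]
By truncation and Fatou's lemma we may assume that $u$ has compact support.
After a translation, the support lies in $[0,\ell]$ for all large $\ell$. For
real $\lm$ the fundamental matrix over $[0,\ell]$ belongs to
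$\mathrm{SU}(1,1)$, and its upper left entry is $a(\lm)\e^{-\ii\lm\ell}$. The
$\ell$-periodic extension of $u$ therefore has the discriminant
$\Delta=2\Re(a\e^{-\ii\lm\ell})$. Theorem~\ref{t:lyap}\,(i) for
$X=\R/\ell\Z$ gives
\[
  \int_K\bigl(\ach_+|\Re(a(\lm)\e^{-\ii\lm\ell})|\bigr)^{q-1}\dd\lm
  \le s_q\n{u}_p^q
\]
for each compact interval $K$. The integrand has the form
$\Phi(\lm,\ell\lm)$, where $\Phi$ is continuous and $2\pi$-periodic in the
second variable. We approximate $\Phi$ uniformly by trigonometric polynomials
in that variable and use the Riemann--Lebesgue lemma. This shows that the
integral tends to $\int_K\Psi_q(|a|)\dd\lm$ as $\ell\to\infty$, and the
inequality follows.

To prove \eqref{psi}, let $A>1$ and $f(\theta)=\ach(A\cos\theta)$ on the
interval $J=\{|\theta|\le\arccos(1/A)\}$. We have $\Psi_2(1)=0$, and the
substitution $t=\sin\theta$ gives
\[
  \frac{\mathrm d}{\mathrm dA}\Psi_2(A)
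  =\frac1\pi\int_J\frac{\cos\theta\dd\theta}{\sqrt{A^2\cos^2\theta-1}}=\frac1A .
\]
So $\Psi_2(A)=\log A$, and Jensen's inequality yields
$\Psi_q(A)\ge(\log A)^{q-1}$. Next, differentiating $\cosh f=A\cos\theta$ twice
in $\theta$, we find $f''=-(1+f'^2)\coth f$. Hence
\[
  (f^2+\theta^2)''=2(1+f'^2)(1-f\coth f)<0 .
\]
Thus Lemma~\ref{l:comp} applies with $R^2=\log A^2$ and gives the other bound
in \eqref{psi}.

Finally, let $u$ be the indicator function of $[0,\ell]$, so that
$\n{u}_p^q=\ell^{q-1}$. For $|\lm|<1$ we have
$|a|\ge|\Delta|/2=\cosh(\ell\sqrt{1-\lm^2})$. By \eqref{psi} and Fatou's lemma,
\[
  \liminf_{\ell\to\infty}\ell^{1-q}\int_\R\Psi_q(|a|)\dd\lm
  \ge\int_{-1}^1(1-\lm^2)^{(q-1)/2}\dd\lm=s_q .
\]
So the constant cannot be lowered.
\end{proof}

\appendix
\section{The three examples}\label{a:ex}

\begin{proof}[Proof of Lemma~\ref{l:ex}]
Let $f$ be the solution \eqref{sol} built from the Weyl function, and let
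$Y(x,z)$ be the fundamental matrix of $Lf=zf$. Note that $\det Y=1$.

(P) Since $m$ is periodic, $f(x+\ell)=\e^{\ii\kappa}f(x)$ with
$\kappa=\ell z+g(z)$. The eigenvalues of $Y(\ell,z)$ are thus
$\e^{\pm\ii\kappa}$, and $\Delta=2\cos\kappa$. On the real axis $\Delta$ is
real, and the boundary values of $\kappa$ from above have imaginary part
$v\ge0$. This gives $v=\ach_+(|\Delta|/2)$.

(E) Let $\Lambda(z)=\lim_{x\to\infty}x^{-1}\int_X\log\n{Y(x,z)}\dd\mu$ be the
Lyapunov exponent in the usual sense. For $\Im z>0$, Birkhoff's ergodic theorem
gives $x^{-1}\log|f(x)|\to-\Im(z+g(z))<0$ almost surely. By Oseledets' theorem
the only possible growth rates are $\pm\Lambda(z)$. Hence
$\Lambda(z)=\Im(z+g(z))$. The function $\Lambda$ is subharmonic on $\C$, being
the decreasing limit of subharmonic functions along $x=2^k$, as in \cite{CS}.
A line segment is not thin at its endpoints \cite[Theorem~3.8.3]{Ra}, so
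\[
  \Lambda(\lm)=\limsup_{\varepsilon\downarrow0}\Lambda(\lm+\ii\varepsilon),
  \qquad\lm\in\R .
\]
Therefore $\Lambda=v$ almost everywhere on $\R$.

(S) Let $\Im z>0$. The integral formula in the proof of Lemma~\ref{l:asy} shows
that $m(x)\to0$ as $x\to+\infty$. So the Jost solution is
\[
  \binom{m(x)}{1}\exp\Bigl(\ii zx+\ii\int_x^\infty\bar um\dd t\Bigr),
\]
and $a(z)=\e^{-\ii g(z)}$. Thus $\log|a|=\Im g$ in the upper half plane, and the
claim follows from the continuity of $a$.
\end{proof}

\bigskip
\footnotesize
\noindent\textit{MSC 2020:} 42A16, 35Q55; secondary 34L40, 37K15, 47B80.

\noindent\textit{Keywords:} Hausdorff--Young inequality, Birkhoff coordinates,
Zakharov--Shabat operator, Lyapunov exponent.

\end{document}
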